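\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}\newcommand{\T}{\mathbb T}
\newcommand{\SL}{\mathrm{SL}}\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}\newcommand{\cD}{\mathcal D}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Stable mobility edges]{Stable Mobility Edges for multi-frequency\\ Schr\"odinger operators and CMV matrices}
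\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Avila, a typical analytic one-frequency Schr\"odinger operator has no critical energies, so its metallic and insulating regimes are separated by spectral gaps. We show that this fails as soon as there are two frequencies. For every $d\ge2$ we construct Diophantine frequency vectors and an open set of analytic potentials on $\T^d$, centered at a sum of cosines, such that the spectrum of every operator in the set contains a Cantor set of mobility edges. Each edge is a critical energy, and it is accumulated both by absolutely continuous spectrum and by spectrum with positive Lyapunov exponent. The same holds for an open set of almost-periodic CMV matrices and split-step quantum walks.
\end{abstract}
\maketitle

\section{Introduction}

Schr\"odinger operators and CMV matrices are the basic models of quantum dynamics on a one-dimensional lattice, in continuous and in discrete time. When their coefficients are almost-periodic, a single operator can conduct at some energies and insulate at others. An energy where the behavior changes is called a \emph{mobility edge}. Such energies have been computed exactly for mosaic and generalized Aubry--Andr\'e operators by Wang--Xia--You--Zheng--Zhou \cite{W}, and for a mosaic quantum walk by Cedzich--Fillman--Li--Ong--Zhou \cite{CFLOZ}. Fedotov and Klopp \cite{FK1} located transitions asymptotically in an adiabatic limit, and coexistence of spectral types is known in further examples \cite{BK,B,Z}.

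Coexistence does not imply that the two regimes meet, since a gap may lie between them. With one frequency this is what typically happens. Avila's global theory \cite{A1} divides the spectrum of an analytic Schr\"odinger operator into subcritical, critical and supercritical energies. The first and last sets are open in the spectrum, so a transition inside the spectrum must occur at a critical energy. Avila proved that, for every irrational frequency, the potentials with no critical energies are open and prevalent. A typical spectrum therefore splits into finitely many pieces, each of a single type. The spectral theory of these pieces is now well understood; see \cite{A2} and, for localization at a fixed Diophantine frequency, \cite{GJ}.

Much less is known with several frequencies. Bourgain \cite{B} found point spectrum at small coupling for two frequencies, and Goldstein--Schlag--Voda \cite{GSV} showed that the spectrum can be an interval at large coupling. These results do not decide whether Avila's picture survives, or whether a mobility edge can stay in the spectrum under all small perturbations.

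We prove that it can. For each $d\ge2$ and suitable Diophantine $\omega\in\T^d$, all analytic potentials near a certain sum of cosines have uncountably many mobility edges in the spectrum. The same is true for an open set of CMV matrices. To our knowledge these are the first open sets of analytic almost-periodic operators on $\Z$ with this property. The phenomenon resembles Newhouse's persistent tangencies \cite{N}.

The proof uses the monodromization of Buslaev--Fedotov \cite{BF}, which is closely related to the renormalizations in \cite{HS,AK}. Here is the mechanism for $d=2$. Suppose the potential has a strong harmonic of amplitude $\lambda<1$ and small frequency $\delta$, and a much slower harmonic of exponentially small amplitude $a$. The strong harmonic creates a lattice of wells. Each level in a well produces a narrow band, described by a new lattice operator. In that operator $a$ is amplified by the inverse tunneling rate, while the strong harmonic leaves a trace of size $\lambda^{1/\delta}$. Thus the two harmonics exchange roles. The tunneling rates of neighboring levels are comparable, so we can always \emph{choose the level} to bring the amplified coupling into a prescribed window. The step can then be repeated forever without adjusting the potential. At every step, other levels give metallic and insulating bands.

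Section~\ref{s:results} states the results, and Section~\ref{s:mono} introduces the frequencies and the monodromy. The renormalization step is proved in Section~\ref{s:step}. Sections~\ref{s:super} and~\ref{s:sub} treat the insulating and the metallic bands, and Section~\ref{s:proof} completes the proofs. An appendix contains the turning point asymptotics.

\section{Model and Results}\label{s:results}

\subsection{Operators and cocycles}
Let $\T^d=\R^d/\Z^d$, and let $\|\cdot\|_r$ be the supremum norm for holomorphic functions on $\{|\Im x_i|<r\}$. For a real potential $V$, consider on $\ell^2(\Z)$
\[
(H_{V,\omega,x}u)_n=u_{n+1}+u_{n-1}+V(x+n\omega)u_n .
\]
Its cocycle at energy $E$ is $S(E-V(x))$, where $S(f)=\left[\begin{smallmatrix}f&-1\\1&0\end{smallmatrix}\right]$.

For $g=(g_0,g_1):\T^d\to\mathbb D^2$, let $\mathcal E_{g,\omega,x}$ be the extended CMV matrix with Verblunsky coefficients
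\[
\alpha_{2n}=g_0(x+n\omega),\qquad \alpha_{2n+1}=g_1(x+n\omega).
\]
Its cocycle at $z\in\partial\mathbb D$ is the two-step Szeg\H o matrix $Z(g_1(x),z)Z(g_0(x),z)\in\mathrm{SU}(1,1)$, where
\[
Z(\alpha,z)=\frac1{\sqrt{1-|\alpha|^2}}\begin{bmatrix}1&-\bar\alpha\\-\alpha&1\end{bmatrix}\begin{bmatrix}z^{1/2}&0\\0&z^{-1/2}\end{bmatrix}.
\]
Generalized extended CMV matrices with the same $\alpha$'s are equivalent by a diagonal unitary \cite[Theorem 2.1]{CFLOZ}. Our results therefore also cover the corresponding split-step quantum walks.

For a cocycle $A$ over $x\mapsto x+\omega$, write $A_n(x)=A(x+(n-1)\omega)\cdots A(x)$ and
\[
L(A;v)=\lim_{n\to\infty}\frac1n\int_{\T^d}\log\|A_n(x+iv)\|\,dx,\qquad L(A)=L(A;0).
\]
We call $A$ \emph{bounded} if $\sup_{n,x}\|A_n(x)\|<\infty$, and \emph{uniformly hyperbolic} if $\|A_n(x)\|\ge ce^{cn}$ for some $c>0$; here $x$ is real. Following \cite{A1}, we call $A$ \emph{critical} if $L(A)=0$ but $L(A;v)>0$ for some arbitrarily small $v$.

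\begin{definition}\label{d:edge}
A spectral parameter is a \emph{mobility edge} if each of its neighborhoods contains
\begin{itemize}
\item[(M)] a set of positive Lebesgue measure on which the cocycle is bounded, and
\item[(I)] an open interval on which $L>0$, and which contains a parameter where the cocycle is not uniformly hyperbolic.
\end{itemize}
\end{definition}

The following standard facts, valid for both models, give the spectral meaning of this definition. The spectrum is independent of $x$ and is the set where the cocycle is not uniformly hyperbolic \cite{DF,DFLY}. By subordinacy theory, a set as in (M) carries nontrivial and purely absolutely continuous spectral measure for every $x$ \cite{DF}, \cite[Chapter 10]{S}. An interval as in (I) meets the spectrum and carries no absolutely continuous spectrum \cite{LS}, \cite[Chapter 10]{S}. On such an interval the half-line operator has pure point spectrum with exponentially decaying eigenfunctions, for a.e.\ $x$ and a.e.\ boundary condition \cite{K}, \cite[Section 12.6]{S}.

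\subsection{Stable mobility edges}

\begin{theorem}\label{t:main}
Let $d\ge2$. There are $a_1,\dots,a_d>0$ and an uncountable set $\mathcal F\subset\T^d$ with the following properties. Each $\omega\in\mathcal F$ is Diophantine with every exponent $\tau>d$, that is, $\inf_{k\ne0}|k|^\tau\|k\cdot\omega\|_\T>0$. For each $\omega\in\mathcal F$ and $r\in(0,1)$ there is $\varepsilon>0$ such that:
\begin{enumerate}
\item[(a)] Let $V_*(x)=-2\sum_ia_i\cos2\pi x_i$. For every real potential $V$ with $\|V-V_*\|_r<\varepsilon$, the spectrum of $H_{V,\omega,x}$ contains a Cantor set of mobility edges, all of which are critical.
\item[(b)] There is an analytic $g_*:\T^d\to(-1,1)^2$, independent of $r$, such that the same conclusion holds for $\mathcal E_{g,\omega,x}$ whenever $g:\T^d\to\mathbb D^2$ and $\|g-g_*\|_r<\varepsilon$.
\end{enumerate}
\end{theorem}

\begin{remark}\mbox{}
\begin{enumerate}
\item By \cite{A1}, part (a) is false for $d=1$, whatever the central potential and the irrational frequency. So the number of frequencies is optimal.
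\item For every operator in these open sets, metallic and insulating spectrum alternate infinitely often.
\item Our frequencies are special, and we make no claim for almost every $\omega$. On the whole line we obtain singular spectrum with positive Lyapunov exponent in (I). We do not prove that it is pure point.
\end{enumerate}
\end{remark}

Both parts follow from a statement about cocycles. A \emph{family} is a holomorphic $\SL(2,\C)$-valued function $A(E,x)$ that is $\Z^d$-periodic in $x$ and real for real arguments. Put $A_*(E,x)=S(E-V_*(x))$.

\begin{theorem}\label{t:cocycle}
For $\omega\in\mathcal F$ and $r>0$ there is $\varepsilon>0$ such that every family which is $\varepsilon$-close to $A_*$ on $\{\dist(E,[1,2])<r,\ |\Im x_i|<r\}$ has a Cantor set of critical mobility edges in $(1,2)$.
\end{theorem}

We fix a large integer $K=K(d)$ below, and afterwards a large integer $q_0$. The constants $c$, $C$ and those implicit in $O(\cdot)$ and $\asymp$ may depend on $d$ and $K$. The symbol $o(1)$ refers to $\delta\to0$ and is uniform in all other data. A quantity is \emph{negligible} if it is $O(e^{-c/\delta})$. The matrix units are denoted by $e_{ij}$.

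\section{Cocycle Dynamics and Monodromy}\label{s:mono}

\subsection{The frequencies}
Choose integers $q_j$ with $Kq_j\le q_{j+1}\le2Kq_j$. By the contraction principle on $[0,1/q_0]^{\mathbb N}$, there is a unique sequence in this space with
\[
\delta_j^{-1}=q_j+\delta_{j+1}\cdots\delta_{j+d}\qquad(j\ge0).
\]
It satisfies $K/2\le\delta_j/\delta_{j+1}\le3K$. The frequency of \emph{level} $j$ is
\[
\omega^{(j)}=(\delta_j,\ \delta_j\delta_{j+1},\ \dots,\ \delta_j\cdots\delta_{j+d-1}).
\]
When the level is understood we write $\omega,\delta,q$, and use primes for the next level. With $\tilde\omega=(\omega_2,\dots,\omega_d)/\delta$ we have $\omega'=(\tilde\omega,\delta^{-1}-q)$. This is the Jacobi--Perron algorithm. Let $\mathcal F$ be the set of all $\omega^{(0)}$ obtained from the fixed $q_0$. It is uncountable, since $\omega^{(0)}$ determines $(q_j)$.

\begin{lemma}\label{l:dc}
For $\tau>d$, every level and all $k\in\Z^d\setminus\{0\}$, we have $\|k\cdot\omega\|_\T\ge c_\tau\delta^{C_\tau}|k|^{-\tau}$.
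\end{lemma}

\begin{proof}
The constants will not depend on $q_0$, so it suffices to treat level $0$. Put $\xi_{-1}=1$ and $\xi_j=\delta_0\cdots\delta_j$; then $\xi_{j+d}=\xi_{j-1}-q_j\xi_j$. Let $k_{-1},\dots,k_{d-1}$ be the standard basis of $\Z^{d+1}$, and set $k_{j+d}=k_{j-1}-q_jk_j$. Then $k_j\cdot(1,\omega)=\xi_j$, and any $d+1$ consecutive $k_j$ form a basis. Since $q_j+1\le(\delta_{j+1}\cdots\delta_{j+d})^{-1/d}$, induction gives $|k_j|\le\xi_j^{-1/d}$.

Choose $m\in\Z$ with $|m+k\cdot\omega|=\|k\cdot\omega\|_\T$, and let $j\ge d$. The vector $(m,k)$ and some $d$ of $k_{j-d},\dots,k_j$ have a nonzero integer determinant. Replace the first coordinate of each vector by its product with $(1,\omega)$ and expand. This gives
\[
1\le C\|k\cdot\omega\|_\T\,\xi_j^{-1}+C|k|\,\xi_j^{1/d}\delta_j^{-d}.
\]
We have $\xi_j\le((3K)^l\delta_j)^{l+1}$ for $l\le j$, and $\delta_j\le K^{-j}$. Hence for small $\eta>0$ there is $j_0\ge d$ with $\delta_j\ge\xi_j^\eta$ for $j\ge j_0$. Take the least $j\ge j_0$ with $C|k|\xi_j^{1/d-d\eta}\le\frac12$, so that $\|k\cdot\omega\|_\T\ge c\xi_j$. If $j=j_0$, then $\xi_j\ge c_\eta\delta_0^{j_0+1}$. Otherwise $\xi_j^{1-\eta}\ge\xi_{j-1}\ge(2C|k|)^{-1/(1/d-d\eta)}$. Now choose $\eta$ small.
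\end{proof}

\subsection{Monodromy}
Given a family $A$ over $\omega$, suppress $E$ and put $\hat A(t,y)=A(t,y+t\tilde\omega)$, where $y$ has $d-1$ components. Let $\Psi$ be an $\SL(2,\C)$-valued solution of
\begin{equation}\label{e:diff}
\Psi(t+\delta,y)=\hat A(t,y)\Psi(t,y)
\end{equation}
that is holomorphic in $(E,t,y)$, periodic in $y$ and real for real arguments. Since $\hat A(t-1,y+\tilde\omega)=\hat A(t,y)$, the matrix
\[
M(t,y)=\Psi(t-1,y+\tilde\omega)^{-1}\Psi(t,y)
\]
is $\delta$-periodic in $t$. The family $A'(y,s)=M(-\delta s,y)$ over $\omega'$ is a \emph{monodromy} of $A$. A \emph{renormalization} is a monodromy followed by a real translation of the variables, a constant real conjugation and a real affine change of the energy.

\begin{lemma}\label{l:transfer}
Let $A'$ be a renormalization of $A$. At corresponding real energies, $A$ is bounded if and only if $A'$ is, and likewise for uniform hyperbolicity. Moreover, within the domain of $\Psi$,
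\[
L(A;v)=\delta L(A';v'),\qquad v=\big(-\delta v_d',\ (v_1',\dots,v_{d-1}')-\delta v_d'\tilde\omega\big).
\]
\end{lemma}

\begin{proof}
For a monodromy and $m=\lfloor n\delta\rfloor$, iterating the definitions gives
\[
A_n(t,y+t\tilde\omega)=\Psi(t+n\delta-m,y+m\tilde\omega)\,A'_m(y,-t/\delta)\,\Psi(t,y)^{-1}.
\]
For $0\le\Re t\le1$ and fixed imaginary parts, the outer factors and their inverses are bounded. The claims follow, using the subadditive ergodic theorem for the last one.
\end{proof}

The next lemma turns approximate solutions of \eqref{e:diff} into exact ones. A similar $\bar\partial$ argument is used in \cite{A3}.

\begin{lemma}\label{l:glue}
Let $G$ be holomorphic and $\SL(2,\C)$-valued on $\{|\Re\zeta|<1,\ |\Im\zeta|<H\}$, and suppose $\eta=(H+1)\sup\|G-I\|$ is small enough. Then there is a holomorphic $\SL(2,\C)$-valued $W=I+O(\eta)$ on $\{-\frac13<\Re\zeta<\frac43,\ |\Im\zeta|<H\}$ with $W(\zeta+1)=G(\zeta)W(\zeta)$. The map $G\mapsto W$ is holomorphic and preserves real symmetry.
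\end{lemma}

\begin{proof}
Fix a smooth $\chi$ equal to $0$ on $(-\infty,\frac13]$ and to $1$ on $[\frac23,\infty)$. Then $W_0(\zeta)=I+\chi(\Re\zeta)(G(\zeta-1)-I)$ is a smooth solution of the equation. The function $R=W_0^{-1}\bar\partial W_0$ extends $1$-periodically. On the cylinder $\{|\Im\zeta|<H\}/\Z$, convolution $\mathcal T$ with $\cot\pi\zeta$ is a right inverse of $\bar\partial$, of norm $O(H+1)$ on $L^\infty$. Solve $Y=I-\mathcal T(RY)$ by a Neumann series. Then $W_0Y=I+O(\eta)$ is a holomorphic solution. Its determinant is periodic, and we divide by its square root. Each operation has the two stated properties.
\end{proof}

\section{The Renormalization Step}\label{s:step}

Let $\cD=\{|E|<100,\ |\Im x_i|<i+1\text{ for }1\le i\le d\}$.

\begin{definition}
A family $A$ on $\cD$ is \emph{admissible} at a given level if there are $a_1\in[e^{-2},e^{-1}]$ and $a_2,\dots,a_d>0$ such that, on $\cD$ and for $2\le i\le d$,
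\begin{gather}
\|A-S(E+2a_1\cos2\pi x_1)\|\le\delta^3,\label{e:a1}\\
\|a_i^{-1}\partial_iA+4\pi\sin(2\pi x_i)e_{11}\|\le\delta^{i+2},\label{e:a2}\\
(6K)^{-(d+1-i)}\le\delta\log(1/a_i)\le(6/K)^{d+1-i}.\label{e:a3}
\end{gather}
\end{definition}

We require $K\ge4\cdot6^{2d+1}$. Then consecutive windows in \eqref{e:a3} are separated by a factor of at least $4$. In particular, $a_2$ and the ratios $a_{i+1}/a_i$ are negligible. In Theorem~\ref{t:main} we take
\[
a_1=e^{-3/2},\qquad a_i=\exp(-q_0K^{i-d-1})\quad(2\le i\le d),
\]
so that $A_*$ is admissible at level $0$.

\begin{prop}\label{p:step}
Let $K$ and then $q_0$ be large, let $A$ be admissible, and let $\beta\in[-\delta^{-1/2},3]$. Then $A$ has a renormalization $A'$ on $\{|E|<101,\ |\Im x_i|<i+\frac32\}$, and there are numbers $a_i'>0$, such that
\begin{equation}\label{e:amps}
|\log a_1'-\beta|\le\tfrac15,\qquad a_i'=(1+o(1))\,a_1'\frac{a_{i+1}}{a_2}\quad(i<d),\qquad a_d'\asymp a_1^{1/\delta},
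\end{equation}
and on $\cD$
\begin{align}
A'&=S(E+2a_1'\cos2\pi x_1)+O(\delta^4),\label{e:r1}\\
\partial_iA'&=a_i'\big(-4\pi\sin(2\pi x_i)e_{11}+O(\delta^{i+3})\big)+O(a_d')\qquad(i<d),\label{e:r2}\\
\partial_dA'&=a_d'\big(-4\pi\sin(2\pi x_d)e_{11}+O(\delta^{d+3})\big).\label{e:r3}
\end{align}
The energy disc of $A'$ corresponds to a disc of negligible radius whose real diameter lies in $(1,2)$. Values of $\beta$ at distance at least $\frac12$ give disjoint discs.
\end{prop}

\begin{coro}\label{c:child}
For $\beta\in\{-\frac54,-\frac74\}$, the family $A'$ is admissible at the next level, even with the right sides of \eqref{e:a1} and \eqref{e:a2} halved.
\end{coro}

\begin{proof}
Clearly $a_1'\in[e^{-2},e^{-1}]$. Recall that $\delta'/\delta\in[\frac1{3K},\frac2K]$. Up to $o(1)$, the number $\delta'\log(1/a_d')$ lies in $[\frac1{3K},\frac4K]$. For $2\le i<d$, again up to $o(1)$,
\[
\delta\log(1/a_i')=\delta\log(1/a_{i+1})-\delta\log(1/a_2)\in\big[\tfrac34(6K)^{-(d-i)},(6/K)^{d-i}\big].
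\]
Multiplying by $\delta'/\delta$ gives \eqref{e:a3}. Hence $a_d'/a_i'$ is negligible for $i<d$. Finally, \eqref{e:r1}--\eqref{e:r3} have one power of $\delta$ to spare.
\end{proof}

The rest of this section proves Proposition~\ref{p:step}. Put $\lambda=a_1$, $N=d+6$ and $f(t)=E+2\lambda\cos2\pi t$.

\subsection{The energy range}
For $2-2\lambda<E<2$ we have $f>0$ on $\R$, and $f=2$ exactly at the points $\pm t_*+\Z$, where $0<t_*<\frac14$. Write $f=2\cosh p$, $p\ge0$, on the barrier $[-t_*,t_*]$, and $f=2\cos\theta$, $0\le\theta<\pi/2$, on the well $[t_*,1-t_*]$. Define
\[
B(E)=\int_{-t_*}^{t_*}p\,dt,\qquad\Phi(E)=\int_{t_*}^{1-t_*}\theta\,dt.
\]
The maximum of $f$ is nondegenerate. Therefore, as $E\downarrow2-2\lambda$, we have $B\to0$ and
\[
B'=\int_{-t_*}^{t_*}\frac{dt}{\sqrt{f^2-4}}\to\frac1{4\sqrt\lambda},\qquad-\Phi'=\int_{t_*}^{1-t_*}\frac{dt}{\sqrt{4-f^2}}\to\infty,
\]
uniformly in $\lambda\in[e^{-2},e^{-1}]$. Let $\cK=\cK_\lambda$ be the interval on which $\frac12(6K)^{1-d}\le B\le2(6/K)^{d-1}$. We fix $K$ so large that $\cK$ is a compact subset of $(2-2\lambda,2)\subset(1,2)$ and
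\begin{equation}\label{e:spacing}
\pi B'/|\Phi'|<\tfrac1{10}\quad\text{on }\cK.
\end{equation}

\subsection{An adapted solution}\label{ss:psi}
We construct $\Psi$ from data $(E,F)$. Here $F$ is holomorphic and $\SL(2,\C)$-valued on $|\Im t|<\frac74$, and
\begin{equation}\label{e:data}
\dist(E,\cK)<\delta^2,\qquad\sup\|F-S(f)\|<\delta^2.
\end{equation}
We apply the construction to $F=\hat A(\cdot,y)$ with $|\Im y_i|<i+\frac32$. By \eqref{e:a1}, this $F$ is within $\delta^3$ of $S(f)$.

The function $f$ stays away from $[-2,2]$ on a fixed periodic neighborhood of
\[
\Gamma=\{\Re t\in\Z,\ |\Im t|\le\tfrac32\}\cup\{1\le|\Im t|\le\tfrac32\}.
\]
There $S(f)$ has a holomorphic eigenvalue $\mu$ with $|\mu|\ge1+c$. It is diagonalized by the unimodular matrix $P_0$ with columns $(1,\mu^{-1})$ and $(1,\mu)/(\mu-\mu^{-1})$. On a smaller fixed neighborhood $\Omega$ of $\Gamma$ there is a unimodular $P=P_0+O(\delta)$ with
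\begin{equation}\label{e:diag}
P(t+\delta)^{-1}F(t)P(t)=\diag(\nu,\nu^{-1})+O(\delta^N),\qquad\nu=\mu+O(\delta).
\end{equation}
Indeed, start from $P_0$, and suppose the left side has diagonal part $D$ and off-diagonal part $R=O(\delta^l)$. Replace $P$ by $Pe^Y$, where $Y$ is the off-diagonal solution of $DY-YD=-R$. By Cauchy's estimate $Y(t+\delta)-Y(t)=O(\delta^{l+1})$, so the off-diagonal part becomes $O(\delta^{l+1})$. This procedure commutes with the translation $t\mapsto t+1$.

Along a horizontal segment in $\Omega$ with $n\le1/\delta$ steps, \eqref{e:diag} gives
\begin{equation}\label{e:prod}
F(t+(n-1)\delta)\cdots F(t)=\Lambda\,P(t+n\delta)\big[\diag(1,\Lambda^{-2})+O(\delta^{N-1})\big]P(t)^{-1},
\end{equation}
where $\Lambda=\prod_{l<n}\nu(t+l\delta)$ and $|\Lambda|\asymp\exp\big(\delta^{-1}\int_0^{n\delta}\log|\mu(t+u)|\,du\big)$.

Near the segment $[-\frac32i,\frac32i]$, a truncated Euler--Maclaurin series provides
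\[
\varphi(t)=\delta^{-1}\int_0^t\log\nu+O(|t|),\qquad\varphi(t+\delta)-\varphi(t)=\log\nu(t)+O(\delta^N).
\]
On the imaginary axis $\mu>1$ for real $E$, so $\Im\log\nu=O(\delta)$ there. Hence $\Re\varphi=O(1)$ for $|\Re t|\le2\delta$. Thus $\Psi_0=P\diag(e^\varphi,e^{-\varphi})$ is bounded there, and $\Psi_0(t+\delta)^{-1}F(t)\Psi_0(t)=I+O(\delta^N)$ for $|\Re t|<\delta$. Lemma~\ref{l:glue}, with $\zeta=t/\delta$, gives an exact solution
\begin{equation}\label{e:psi}
\Psi=P\diag(e^\varphi,e^{-\varphi})\big(I+O(\delta^{N-1})\big),\qquad-\tfrac\delta3<\Re t<\tfrac{4\delta}3,\quad|\Im t|<\tfrac32.
\end{equation}
We extend it to the strip by the difference equation and denote it by $\Psi[F]$. Since $\hat A(\cdot,y+\tilde\omega)=F(\cdot+1)$, the monodromy is
\begin{equation}\label{e:M}
M(t)=\Psi[F(\cdot+1)](t+q\delta-1)^{-1}\,F(t+(q-1)\delta)\cdots F(t)\,\Psi[F](t).
\end{equation}
Here $q\delta-1=O(\delta^3)$, so \eqref{e:psi} applies to both outer factors when $0\le\Re t\le\delta$.

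All these objects depend holomorphically on $(E,F)$. Cauchy's estimate, in $E$ and along curves $Fe^{wX}$ with $X$ traceless, gives the following principle.
\begin{itemize}
\item[(L)] A holomorphic quantity bounded by $Q$ on \eqref{e:data} has derivative $O(\delta^{-2}Q)$ with respect to $(E,F)$ wherever both left sides in \eqref{e:data} are $O(\delta^3)$.
\end{itemize}

\subsection{The monodromy far from the real axis}
For $\Im t\ge1$, the function $\mu(t)e^{2\pi it}$ is a zero-free holomorphic function of $e^{2\pi it}$, with value $\lambda$ at $0$. The mean of $\log|\mu|$ on a horizontal line is therefore $\log\lambda+2\pi|\Im t|$. The same holds for $\Im t\le-1$. By \eqref{e:prod}--\eqref{e:M} and periodicity,
\begin{equation}\label{e:top}
M(t)=m(t)\big(e_{11}+O(\delta^{N-1})\big),\qquad|m(t)|\asymp(\lambda e^{2\pi|\Im t|})^{1/\delta}\qquad(1\le|\Im t|\le\tfrac43),
\end{equation}
with a scalar $m(t)$.

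\subsection{Choosing a level in the well}
Take $y=0$ and $E\in\cK$. For $0\le n\le q$, name the columns of the two solutions by
\[
T_n=\Psi(n\delta,0)=(U_n,V_n),\qquad\Psi(n\delta-1,\tilde\omega)=(\tilde V_n,\tilde U_n).
\]
By \eqref{e:psi}, $U$ grows from the barrier at $0$ into the well, and $\tilde U$ grows from the barrier at $1$ into the well. Lemma~\ref{l:wkb} applies to $U$, and after the reflection $n\mapsto q-n$ to $\tilde U$. Locally uniformly in the open well, their first components are
\begin{align*}
u_n&=\gamma\,e^{B/2\delta}(\sin\theta(n\delta))^{-1/2}\Big[\cos\Big(\delta^{-1}\!\int_{t_*}^{n\delta}\theta-\tfrac\pi4\Big)+o(1)\Big],\\
\tilde u_n&=\tilde\gamma\,e^{B/2\delta}(\sin\theta(n\delta))^{-1/2}\Big[\cos\Big(\delta^{-1}\!\int_{n\delta}^{1-t_*}\theta-\tfrac\pi4\Big)+o(1)\Big].
\end{align*}
Here $\gamma,\tilde\gamma$ are positive continuous functions of $(\lambda,E)$ alone. Taking the Wronskian at $n_0=\lfloor q/2\rfloor$, we find
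\[
M(0)_{11}=\det(U_{n_0},\tilde U_{n_0})=\gamma\tilde\gamma\,e^{B/\delta}\big(\cos(\Phi/\delta)+o(1)\big).
\]
This function is real and continuous in $E$. Away from the endpoints of $\cK$, it therefore has a zero within $o(\delta)$ of each zero of $\cos(\Phi/\delta)$. Select one such zero $E_0$ for each.

At $E_0$ we have $\tilde U=bU$, where $b$ is real and $|b|=\tilde\gamma/\gamma+o(1)$. Define
\[
\cN=-\sum_{n<q}\det\big(U_{n+1},\partial_E\hat A(n\delta,0)U_n\big),\qquad
J_l=-\cN^{-1}\sum_{n<q}\det(U_{n+1},e_{11}U_n)\,e^{2\pi in\omega_l}.
\]
By \eqref{e:a1} and Cauchy's estimate, both determinants equal $-u_n^2+O(\delta^3\|U_n\|^2)$. By Lemma~\ref{l:wkb}(i) for $U$ and $\tilde U$, the sites outside $[t_*+\eta,1-t_*-\eta]$ contribute at most $C(\sqrt\eta+o(1))\delta^{-1}e^{B/\delta}$ to $\sum\|U_n\|^2$. Inside this interval the squared cosine averages to $\frac12$. Also $q\omega_l=O(\delta)$ for $l\ge2$. Therefore
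\begin{equation}\label{e:N}
\cN=(1+o(1))\frac{\gamma^2e^{B/\delta}}{2\delta}\int_{t_*}^{1-t_*}\frac{dt}{\sin\theta}\asymp\sum_{n\le q}\|U_n\|^2,\qquad J_l=1+O(\delta)\quad(l\ge2).
\end{equation}
Put $a_i'=|b|\,\cN\,|J_{i+1}|\,a_{i+1}$ for $i<d$. Then
\[
\log a_1'=B(E_0)/\delta+\log a_2+\log(1/\delta)+\gamma_1(\lambda,E_0)+o(1)
\]
with $\gamma_1$ continuous. Consecutive choices of $E_0$ are $(\pi+o(1))\delta/|\Phi'|$ apart. By \eqref{e:spacing}, their values of $\log a_1'$ differ by at most $\frac1{10}+o(1)$. By \eqref{e:a3} and the definition of $\cK$, these values run from below $-c/\delta$ to above $c/\delta$. We fix $E_0$ with $|\log a_1'-\beta|\le\frac15$. Values of $\beta$ at distance at least $\frac12$ lead to different $E_0$, and these are at least $c\delta$ apart.

We also need to know that $V$ is small. Take $n_1=\lfloor c/\delta\rfloor$ with $[-c,c]\subset\Omega$. For $n\le n_1$, formulas \eqref{e:prod} and \eqref{e:psi} give $\|V_n\|\le C(\delta^{N-1}|\Lambda|+|\Lambda|^{-1})$. Propagating from $n_1$ by Lemma~\ref{l:wkb}(i), we obtain $\|V_n\|\le C\delta^{N-2}e^{B/2\delta}$ for all $n\le n_0$. The same bound holds for $\tilde V_n$ when $n\ge n_0$.

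Let $M^0$ be $M(0)$ at $(E,y)=(E_0,0)$. The identities $(U,V)=(\tilde V,\tilde U)M^0$ and $\det M^0=1$ give $V=-b\tilde V+M^0_{22}\tilde U$. Evaluate this first at $n_0$, where $\|\tilde U_{n_0}\|\asymp e^{B/2\delta}$, and then at $n\ge n_0$. We conclude that
\begin{equation}\label{e:M0}
M^0=\begin{bmatrix}0&-b\\1/b&O(\delta^{N-2})\end{bmatrix},\qquad\|V_n\|\le C\delta^{N-2}\cN^{1/2}\quad(0\le n\le q).
\end{equation}

\subsection{The monodromy on the chosen band}
Now let $E$ and $y$ be complex, with $|E-E_0|\le C/\cN$ and $|\Im y_i|<i+\frac32$. We keep $T_n,U_n,V_n$ at their values for $(E_0,0)$. Let $R_n$ be the difference between $\hat A(n\delta,y)$ at energy $E$ and $\hat A(n\delta,0)$ at energy $E_0$. Since $a_2\cN\asymp a_1'\le C$, we have $\|R_n\|\le C/\cN$.

By (L), the outer factors of \eqref{e:M} at $t=0$ differ negligibly from their values at $(E_0,0)$, and their $y_i$-derivatives are $O(\delta^{-2}a_{i+1})$. Up to these changes,
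\[
M(0)=M^0(I+X_{q-1})\cdots(I+X_0),\qquad X_n=T_{n+1}^{-1}R_nT_n.
\]
Every entry of $X_n$ except the lower left one contains a factor $V_n$ or $V_{n+1}$. By \eqref{e:N} and \eqref{e:M0},
\[
X_n=z_ne_{21}+O(\delta^{N-2}\cN\|R_n\|),\qquad z_n=\det(U_{n+1},R_nU_n),\qquad\sum|z_n|\le C.
\]
The same formula holds for $\partial_{y_i}X_n$, with $\partial_{y_i}R_n=O(a_{i+1})$ in place of $R_n$. Since $e_{21}^2=0$, each partial product is $I+(\sum z_n)e_{21}+O(\delta^{N-3})$, the sum running over its factors. Put $z=\sum_{n<q}z_n$ and $D=\diag(b,1)$. Using the product rule for the derivative, we get
\begin{align*}
D^{-1}M(0)D&=S(-bz)+O(\delta^{N-3}),\\
\partial_{y_i}\big(D^{-1}M(0)D\big)&=-b\,(\partial_{y_i}z)\,e_{11}+O(\delta^{N-3}\cN a_{i+1}).
\end{align*}
To compute $z$, expand $R_n$ to first order in $E-E_0$ and integrate \eqref{e:a2} in $y$. The argument $x_{i+1}$ at step $n$ is $y_i+n\omega_{i+1}$. The terms $\cN|E-E_0|^2$ and $\cN a_l$, $l\ge3$, are negligible. By the definitions of $\cN$ and $J_l$,
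\begin{align*}
-bz&=b\cN(E-E_0-2a_2\Re J_2)+2b\cN a_2|J_2|\cos(2\pi y_1+\arg J_2)+O(\delta^4),\\
-b\,\partial_{y_i}z&=b\cN a_{i+1}\big(-4\pi|J_{i+1}|\sin(2\pi y_i+\arg J_{i+1})+O(\delta^{i+3})\big).
\end{align*}
Take $b\cN(E-E_0-2a_2\Re J_2)$ as the new energy. Translate each $y_i$ to remove $\arg J_{i+1}$ and the sign of $b$. Then $D^{-1}M(0)D$ satisfies \eqref{e:r1} and \eqref{e:r2}.

\subsection{The new harmonic}
It remains to find the dependence on $s$. For the almost-Mathieu operator the answer is suggested by Chambers' formula; here we read it from \eqref{e:top}. Write $M(-\delta s)=\sum_lM_le^{2\pi ils}$. Using \eqref{e:top} on $\Im t=\pm\frac43$,
\begin{equation}\label{e:fourier}
\|M_l\|\le C\lambda^{1/\delta}e^{-8\pi(|l|-1)/(3\delta)}\qquad(l\ne0).
\end{equation}
Thus $M(-\delta s)-M(0)=O(\lambda^{1/\delta})$ for $|\Im s|<d+1$. By Cauchy's estimate, the same holds for the $y$-derivatives when $|\Im y_i|<i+1$. In particular $M_0=O(1)$. Evaluating the series at $t=i$ gives
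\[
M(i)=M_1e^{2\pi/\delta}+O\big(1+\lambda^{1/\delta}e^{4\pi/(3\delta)}\big).
\]
The error is negligible relative to $\|M(i)\|\asymp(\lambda e^{2\pi})^{1/\delta}$. By (L), so is the variation of $M(i)$ over our range of $(E,y)$. Hence \eqref{e:top} yields
\[
M_1=m_1\big(e_{11}+O(\delta^{N-1})\big),\qquad|m_1|\asymp\lambda^{1/\delta},
\]
with a constant $m_1$. By real symmetry, $M_{-1}$ has the same form with $\bar m_1$. Put $a_d'=|m_1|$, let $A'=D^{-1}M(-\delta s)D$, and translate $s$ to remove $\arg m_1$. The modes with $|l|\ge2$ are negligible relative to $a_d'$ by \eqref{e:fourier}, so \eqref{e:r3} holds. The bounds on $M(-\delta s)-M(0)$ carry \eqref{e:r1} and \eqref{e:r2} over to $A'$. This proves Proposition~\ref{p:step}.\qed

\section{Spectrum in the Supercritical Regime}\label{s:super}

In this section and the next we use the fibered rotation number $\rot\in\T$ of a real cocycle homotopic to a constant \cite{H}. It is continuous, locally constant on uniformly hyperbolic cocycles, and invariant under conjugacies homotopic to a constant. If $\mathcal R_\phi$ is the rotation by $2\pi\phi$, then $\|\rot(A)-\phi\|_\T\le C\sup\|A-\mathcal R_\phi\|$.

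\begin{lemma}\label{l:super}
Let $A'$ be given by Proposition~\ref{p:step} with $\beta=3$. Then $L(A')>0$ for all $E\in[-60,60]$, and $A'$ is not uniformly hyperbolic for some $E\in(-60,60)$.
\end{lemma}

\begin{proof}
We use the complexification argument of Herman and Sorets--Spencer \cite{H,SS}. Here $16<a_1'<25$. Let $\ell(v)=L(A';(v,0,\dots,0))$, which is a convex function of $v$. For $\Im x_1=v\in[1,\frac32]$, estimate \eqref{e:r1} gives $A'=a_1'e^{-2\pi ix_1}(e_{11}+R)$ with $\|R\|\le0.01$. Such matrices preserve the cone $|w_2|\le|w_1|$, and hence $|\ell(v)-\log a_1'-2\pi v|\le0.03$. By convexity,
\[
\ell(0)\ge3\ell(1)-2\ell(\tfrac32)\ge\log16-0.15>0.
\]
For real $x$ and $E=\pm60$, the matrix $\pm A'$ preserves the real cone $|w_2|\le w_1$. So the rotation number is $0$ at $E=60$ and $\frac12$ at $E=-60$. It would be constant if $A'$ were uniformly hyperbolic on $(-60,60)$.
\end{proof}

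\section{Absolutely Continuous Spectrum in the Subcritical Regime}\label{s:sub}

\begin{lemma}\label{l:sub}
Let $A'$ be given by Proposition~\ref{p:step} with $\beta=-\delta^{-1/2}$. Then $A'$ is bounded for a set of $E\in[-1,1]$ of positive measure.
\end{lemma}

\begin{proof}
This is the Dinaburg--Sinai scheme \cite{DS}. We recall it to check its dependence on the Diophantine constant. By \eqref{e:amps}--\eqref{e:r3}, for $E\in[-1,1]$ a bounded constant conjugation brings $A'$ to the form $\mathcal R_\phi e^F$, where
\[
2\cos2\pi\phi=E+o(1),\qquad\|F\|_1\le\epsilon_0:=Ce^{-\delta^{-1/2}}.
\]
By Lemma~\ref{l:dc}, $\|k\cdot\omega'\|_\T\ge\kappa|k|^{-d-1}$ with $\kappa=\delta^{C}$ and $C\ge1$. Let $X$ be the closed set of $E\in[-1,1]$ for which
\[
\|2\rot(E)-k\cdot\omega'\|_\T\ge\kappa(1+|k|)^{-d-1}\qquad\text{for all }k\in\Z^d.
\]
The rotation number covers an interval of length at least $\frac17$, and the excluded values have measure $O(\kappa)$. So $\rot(X)$ has positive measure.

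Fix $E\in X$, and put $\sigma_n=2^{-n-2}$ and $\epsilon_{n+1}=\epsilon_n^{3/2}$. Suppose that after $n$ steps the cocycle is $\mathcal R_\phi e^F$, with $\|F\|\le\epsilon_n$ on the strip of width $1-\sum_{l<n}\sigma_l$. Let $\tilde F$ be the truncation of $F$ to the modes $|k|\le\sigma_n^{-1}\log(1/\epsilon_n)$, and let $F_0$ be the antisymmetric part of its mean. We have $\|\rot(E)-\phi\|_\T\le C\epsilon_n$, and $\epsilon_0$ is smaller than any fixed power of $\kappa$. Hence $\|2\phi\pm k\cdot\omega'\|_\T\ge\frac\kappa2(1+|k|)^{-d-1}$ for these modes. The equation
\[
\mathcal R_\phi^{-1}Y(x+\omega')\mathcal R_\phi-Y(x)=\tilde F(x)-F_0
\]
therefore has a real traceless solution with $\|Y\|\le C\kappa^{-1}\sigma_n^{-2d-1}\epsilon_n$ on the strip narrowed by $\sigma_n$. Conjugation by $e^Y$ gives the rotation $\mathcal R_\phi e^{F_0}$, with a new error at most $C\kappa^{-2}\sigma_n^{-4d-2}\epsilon_n^2\le\epsilon_{n+1}$. The conjugacies converge. Thus $A'$ is conjugate to a constant rotation, and in particular it is bounded.

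Applying this conjugacy at nearby energies shows that $\rot$ is pointwise Lipschitz at each $E\in X$. If $X$ had measure zero, then so would $\rot(X)$.
\end{proof}

\section{Stability of the Mobility Edges}\label{s:proof}

\subsection{Perturbations on a narrow strip}
Admissibility involves wide strips, while $r$ may be small. The width needed at level $0$ shrinks as we renormalize, and we use this first. For a vector $h$ of strip widths, put
\[
\mathcal W_\delta(h)=(\delta h_d,\ h_1+\delta h_d,\ \dots,\ h_{d-1}+\delta h_d),
\]
and let $h^*_i=i+\frac54$. The map $\mathcal W_\delta$ is monotone, and $\mathcal W_\delta(h^*)\le h^*$ componentwise. Apply $\mathcal W_{\delta_{j-1}},\mathcal W_{\delta_{j-2}},\dots$ successively to $h^*$. After $d$ steps every entry is $O(\delta_{j-d})$. Each later step multiplies the largest entry by at most $1+\delta_l$. Hence
\begin{equation}\label{e:widths}
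\mathcal W_{\delta_0}\circ\cdots\circ\mathcal W_{\delta_{j-1}}(h^*)\to0\qquad(j\to\infty).
\end{equation}

\begin{lemma}\label{l:open}
Given $\omega\in\mathcal F$ and $r>0$, there are $j$ and $\varepsilon>0$ such that every family as in Theorem~\ref{t:cocycle} has a $j$-fold renormalization that is admissible at level $j$.
\end{lemma}

\begin{proof}
Let $A_*^{(l)}$ be the successive renormalizations of $A_*$ with $\beta=-\frac54$. Fix $l$ and $h\le h^*$, and let $\Psi$ be the solution used to pass from $A_*^{(l)}$ to $A_*^{(l+1)}$. Restrict the energy to a relatively compact subdisc of the domain of $A_*^{(l+1)}$.

Suppose $A\to A_*^{(l)}$ uniformly on the strip of widths $\mathcal W_{\delta_l}(h)$. Then $\Psi(t+\delta_l,y)^{-1}\hat A(t,y)\Psi(t,y)\to I$ uniformly for $|\Re t|<\delta_l$, $|\Im t|<\delta_lh_d$ and $|\Im y_i|<h_i$. Lemma~\ref{l:glue} gives a solution $\Psi W$ of \eqref{e:diff} for $A$, with $W\to I$. Using the same translation, conjugation and change of energy as before, we obtain renormalizations $A'\to A_*^{(l+1)}$, uniformly on the strip of widths $h$.

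Choose $j\ge1$ so large that the widths in \eqref{e:widths} are less than $r$, and the energy disc of $A_*^{(j)}$ has radius less than $r$ in the original variable. Apply the preceding paragraph $j$ times. As $\varepsilon\to0$, we obtain $j$-fold renormalizations that tend to $A_*^{(j)}$ on $\{|E|<100,\ |\Im x_i|<h_i^*\}$. Their $x$-derivatives converge on $\cD$. The margin in Corollary~\ref{c:child} shows that they are admissible for small $\varepsilon$.
\end{proof}

\subsection{The Cantor set}
\begin{proof}[Proof of Theorem~\ref{t:cocycle}]
Start from the admissible family of Lemma~\ref{l:open}, and apply Corollary~\ref{c:child} repeatedly with both values of $\beta$. This produces an infinite binary tree of admissible families. To each family attach its energy interval $[-60,60]$, expressed in the original variable. The intervals of two children are disjoint and lie in the part $(1,2)$ of their parent's interval. The lengths tend to zero, so the branches of the tree define a Cantor set.

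Let $E$ belong to this set. Let $A^{(j)}$ be the families along its branch, and let $E_j\in(1,2)$ be the corresponding energies. Every neighborhood of $E$ contains the interval of some $A^{(j)}$. Apply Lemmas~\ref{l:super} and~\ref{l:sub} to renormalizations of this family, and return to level $0$ by Lemma~\ref{l:transfer}. This gives (I) and (M), so $E$ is a mobility edge.

By Lemma~\ref{l:transfer}, $L(A(E,\cdot))=\delta_0\cdots\delta_{j-1}L(A^{(j)}(E_j,\cdot))$, and the last factor is bounded by \eqref{e:a1}. Hence $L(A(E,\cdot))=0$.

On the other hand, $|E_j+2a_1\cos2\pi x_1|\ge70$ when $\Im x_1=1$ and $a_1\ge e^{-2}$. The cone argument of Lemma~\ref{l:super} gives $L(A^{(j)}(E_j,\cdot);(1,0,\dots,0))>0$. Pull this imaginary vector back by Lemma~\ref{l:transfer}. At each level it lies inside the strip whose widths are the corresponding image of $h^*$, so the lemma applies. We obtain vectors $v_j$ with $L(A(E,\cdot);v_j)>0$, and $v_j\to0$ by \eqref{e:widths}. Thus $E$ is critical.
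\end{proof}

A cocycle with $L=0$ is not uniformly hyperbolic, so these energies belong to the spectrum. Together with Lemma~\ref{l:dc}, this proves Theorem~\ref{t:main}(a).

\subsection{CMV matrices}
\begin{proof}[Proof of Theorem~\ref{t:main}(b)]
We use the Geronimus relations \cite[Section 13.1]{S} at the level of cocycles. For a small fixed $c_0>0$, the contraction principle gives real-symmetric solutions of
\[
w^\pm(x)=1\mp c_0V_*(x)-\frac{c_0^2}{w^\pm(x-\omega)},\qquad\|w^\pm-1\|_1\le\tfrac12.
\]
On $\T^d$ we have $w^\pm>0$ and $w^++w^-<2$. Define $g_*$ by
\[
g_{*,0}=\frac{w^--w^+}{w^-+w^+},\qquad g_{*,1}(x-\omega)=1-w^+(x)-w^-(x).
\]
Write $w_n^\pm=w^\pm(x+n\omega)$, so that $2w_n^\pm=(1-\alpha_{2n-1})(1\mp\alpha_{2n})$. The two numbers $c_0^2/w_{n-1}^\pm$ have sum $1+\alpha_{2n-1}$ and ratio $(1+\alpha_{2n-2})/(1-\alpha_{2n-2})$. Hence $2c_0^2/w^\pm_{n-1}=(1+\alpha_{2n-1})(1\pm\alpha_{2n-2})$. It follows that
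\begin{equation}\label{e:ger}
\begin{aligned}
4c_0^2&=(1-\alpha_{2n-1})(1-\alpha_{2n}^2)(1+\alpha_{2n+1}),\\
2c_0V_*(x+n\omega)&=(1-\alpha_{2n-1})\alpha_{2n}-(1+\alpha_{2n-1})\alpha_{2n-2}.
\end{aligned}
\end{equation}
Conjugation by $\left[\begin{smallmatrix}1&i\\1&-i\end{smallmatrix}\right]$ maps $\mathrm{SU}(1,1)$ to $\SL(2,\R)$. With $z=e^{i\vartheta}$ and $\sigma_n=(1+\alpha_{2n+1})/(1-\alpha_{2n+1})$, it turns the two-step Szeg\H o matrix of $g_*$ into
\[
\frac{\diag(\sigma_n^{-1/2},\sigma_n^{1/2})}{\sqrt{1-\alpha_{2n}^2}}\begin{bmatrix}\cos\vartheta-\alpha_{2n}&-\sin\vartheta\\\sin\vartheta&\cos\vartheta+\alpha_{2n}\end{bmatrix}.
\]
Put $\tau_n=\sqrt{\sigma_n(1-\alpha_{2n}^2)}$. An orbit $(X_n,Y_n)$ of these matrices satisfies
\[
Y_n\sin\vartheta=(\cos\vartheta-\alpha_{2n})X_n-\tau_nX_{n+1}=\tau_{n-1}X_{n-1}-\sigma_{n-1}(\cos\vartheta+\alpha_{2n-2})X_n.
\]
By \eqref{e:ger}, the sequence $u_n=X_n/\sqrt{1-\alpha_{2n-1}}$ solves $H_{V_*,\omega,x}u=Eu$ with $E=c_0^{-1}\cos\vartheta$. For $E$ near $[1,2]$ we take $\vartheta$ near $\pi/2$. The map $(X_n,Y_n)\mapsto(u_n,u_{n-1})$ is then an invertible real-analytic function of $(E,x+n\omega)$, and it conjugates the Szeg\H o family of $g_*$ to $A_*$. Its determinant is invariant under the translation, hence independent of $x$.

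Now apply the same conjugacy to the Szeg\H o family of $g$, extending $\bar g$ holomorphically as $\overline{g(\bar x)}$. The result is a family that tends to $A_*$ on a fixed complex neighborhood of $[1,2]\times\T^d$ as $\|g-g_*\|_r\to0$. Theorem~\ref{t:cocycle} completes the proof.
\end{proof}

\appendix
\section{Turning Point Asymptotics}

The following connection formula is classical; see \cite{FK2} for sharper versions and references. We use the notation of Section~\ref{s:step} and extend $p$ by zero to the well.

\begin{lemma}\label{l:wkb}
Let $t_n=t_0+n\delta$ with $t_0=o(\delta)$, and let $F_n=S(f(t_n))+O(\delta^3)$. Suppose $U_{n+1}=F_nU_n$ and $U_0=(1,e^{-p(0)})+o(1)$. Uniformly in $\lambda\in[e^{-2},e^{-1}]$ and $E\in\cK_\lambda$:
\begin{enumerate}
\item[(i)] For $0\le m\le n$ and $t_n\le\frac23$,
\[
\|F_{n-1}\cdots F_m\|\le C\delta^{-1/3}e^{\delta^{-1}\int_{t_m}^{t_n}p},\qquad
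\|U_n\|\le C(|t_n-t_*|+\delta^{2/3})^{-1/4}e^{\delta^{-1}\int_0^{t_n}p}.
\]
\item[(ii)] For $t_n$ in compact subsets of $(t_*,1-t_*)$, the first component of $U_n$ is
\[
2\Big(\frac{\sinh p(0)}{\sin\theta(t_n)}\Big)^{1/2}e^{B/2\delta}\Big[\cos\Big(\delta^{-1}\int_{t_*}^{t_n}\theta-\frac\pi4\Big)+o(1)\Big].
\]
\end{enumerate}
\end{lemma}

\begin{proof}
First let $F_n=S(f(t_n))$. Put $\varrho=|t-t_*|$ and fix $T\ge1$. Let $\hat p=p$ on the barrier and $\hat p=i\theta$ on the well, and set
\[
\psi_\pm=(\sinh\hat p)^{-1/2}\exp\Big(\pm\delta^{-1}\int_{t_*}^t\hat p\Big).
\]
Suppose $\varrho\ge T\delta^{2/3}$ and $t$ stays away from the other turning points. Taylor expansion gives
\[
\psi_\pm(t+\delta)+\psi_\pm(t-\delta)-f(t)\psi_\pm(t)=O(\delta^2\varrho^{-2})\psi_\pm(t),
\]
because the terms of order $\delta$ cancel. Take the columns $(\psi_\pm(t),\psi_\pm(t-\delta))$, divided by their exponential factors at $t$, as a frame. This frame has norm $O(\varrho^{-1/4})$ and determinant of modulus $\asymp1$. In it, one step of the recursion is $\diag(e^w,e^{-w})(I+O(\delta^2\varrho^{-5/2}))$, where $w=\delta^{-1}\int_t^{t+\delta}\hat p$. These errors sum to $O(T^{-3/2})$.

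For $\varrho\le T\delta^{2/3}$, use the coordinates $\delta^{1/6}(u_n,\delta^{-1/3}(u_n-u_{n-1}))$ and the variable $\zeta=\delta^{-2/3}(t-t_*)$. The recursion becomes a consistent Euler scheme, with step $\delta^{1/3}$, for the Airy equation $u''=f'(t_*)\zeta u$. Its propagators on $[-T,T]$ are bounded and converge to those of this equation. At $\zeta=\pm T$ the change between the two frames is bounded, with bounded inverse. Taking $T=1$ proves (i).

At $\zeta=-T$, our solution equals $(\sinh p(0))^{1/2}e^{B/2\delta}\psi_+$ in the first frame, up to a relative error $O(T^{-3/2})+o(1)$. This matches the Airy solution that decays to the left. The asymptotics of $\mathrm{Ai}$ at the two ends of the real line turn $\psi_+$ into $2(\sin\theta)^{-1/2}\cos(\delta^{-1}\int_{t_*}^t\theta-\pi/4)$ at $\zeta=T$. By the bounds just proved, the relative error grows by a factor independent of $T$. Letting $\delta\to0$ and then $T\to\infty$ proves (ii).

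Finally, by Duhamel's formula and the first bound in (i), the perturbation $O(\delta^3)$ changes each product by $O(\delta^{4/3})$ times its exponential factor. This affects neither statement.
\end{proof}

\end{document}
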